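\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{corol}{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}

\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\bk}{{\boldsymbol k}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\sC}{\mathsf C}
\newcommand{\sT}{\mathsf T}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\hh}{h}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\mult}{e}

\begin{document}

\title{The size of matrix factorizations in positive characteristic}
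\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a hypersurface of characteristic $p$ whose singular locus has large
codimension $c$, every non-free maximal Cohen-Macaulay module needs at least
$\exp(\kappa_p\,c^{2/3})$ generators, where $\kappa_p>0$ depends only on $p$.
\end{abstract}

\keywords{Matrix factorizations, ACM and Ulrich bundles,
Buchweitz-Greuel-Schreyer conjecture}
\subjclass[2020]{13C14; 13A35; 14J60}

\maketitle

Given a regular local ring $(S,\fm)$ and a non-zero element $f\in\fm$, a matrix
factorization of $f$ of size $s$ is a pair of $s\times s$ matrices
$(\varphi,\psi)$ with $\varphi\psi=\psi\varphi=f\cdot\mathrm{id}$. It is reduced
if all entries lie in $\fm$. Taking the cokernel of $\varphi$ identifies reduced
factorizations with maximal Cohen-Macaulay (MCM) modules over $S/(f)$ without
free summands, see \cite{Eis80}. When $f$ is a form defining a smooth projective
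hypersurface, graded factorizations correspond to arithmetically Cohen-Macaulay
(ACM) bundles, and those with $\varphi$ linear to Ulrich bundles. We refer to
\cite{Bea18} for this dictionary.

In low dimension such objects can be small. For instance, Faenzi proved that all
polarized K3 surfaces carry Ulrich bundles of rank $2$, see \cite{Fae19}. Some
smooth surfaces have no Ulrich bundle at all (cf.\ \cite{Ang26}), but
hypersurfaces always have one (cf.\ \cite{HUB91}), so for them the problem is
how small these objects can be. Buchweitz, Greuel and Schreyer conjectured in
\cite{BGS87} that, if the singular locus has codimension $c$ in $S/(f)$, then a
non-free MCM module has rank at least $2^{\lfloor c/2\rfloor-1}$. In particular a
reduced factorization should have size at least $2^{\lfloor c/2\rfloor}$.

Here is a brief account of the literature. The conjecture holds for quadrics by
\cite{Kno87}, and for generic forms of given degree and strength by
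\cite{Erm21}, where the known cases of low rank are also surveyed. For Ulrich
bundles in characteristic zero there is a linear bound in \cite{LRT26} and, for
each fixed degree, an exponential one in \cite{DRV26}. For arbitrary modules
over arbitrary hypersurfaces, the published bound that we know of is linear in
$c$, see \cite{Bru81}. The parallel problem for bounded free complexes has seen
much more progress, cf.\ \cite{Wal17,IW18,Van26}. The lower bounds there use a
finite filtration with free quotients having zero differential, and periodic
complexes need not have one.

\medskip

In this note we prove a bound which is exponential in $c^{2/3}$ and holds for
every matrix factorization in positive characteristic. We assume no grading, no
stability, no genericity and no restriction on the multiplicity of $f$. This
falls short of the conjecture: the exponent is $c^{2/3}$ rather than $c$, we
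bound the number of generators rather than the rank, and characteristic zero is
not covered.

\medskip

For the precise statement, put:
\[
\beta_p(c)=\frac{1}{40\sqrt{c+1}}\,
\exp\left(\frac1{12}\left(\frac{c^2}{p}\right)^{1/3}\right).
\]

\begin{thm}\label{main}
Let $S$ be a regular local ring of characteristic $p>0$ and let $0\neq f\in\fm$.
Assume that the singular locus of $R=S/(f)$ has codimension at least $c$ in $R$.
Then every non-zero reduced matrix factorization of $f$ has size at least
$\beta_p(c)$. Equivalently, every non-free MCM module over $R$ needs at least
$\beta_p(c)$ generators.
\end{thm}

The proof studies the endomorphism complex $G$ of the factorization in three
steps. First, a deformation of the $p$-th tensor power of $G$ shows that, if $G$
has small rank, then its homology is much shorter than its annihilator would
allow. Next we choose a system of parameters for which the identity of $G$
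survives for a long time along the generic curve. Finally we tensor $G$ with the
cohomology of a supernatural bundle in the sense of \cite{ES09}. Half of the
roots of this bundle coincide, and the others are those of a Chebyshev
polynomial. The first step bounds the homology of the product from above, the
second bounds it from below, and comparing the two gives the theorem.

Several ingredients are borrowed. Bounding homology by deforming to the Tate
construction is the idea of VandeBogert's proof of Carlsson's conjecture in
characteristic two, see \cite{Van26}. The relation between cyclic powers and
Frobenius is found in \cite{Kal08,NS18}. Pairing free complexes with
supernatural bundles comes from Boij-S\"oderberg theory (cf.\ \cite{ES09,EE17}),
and Frobenius limits are used in that context in \cite{IMW23}. Claim
\ref{ortho} below is a local form of the orthogonality theorem of \cite{BDPP13}.

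\medskip

We begin with some conventions. A \emph{periodic complex} is a finitely
generated free $\ZZ/2$-graded module with an odd endomorphism $\delta$ of square
zero. Bounded complexes are regarded as $\ZZ/2$-graded. We write $\ell$ for
length, $h(X)$ for the total length of the homology of $X$, and
$K(y_1,\dots,y_i)$ for the Koszul complex. Tensoring with a periodic complex
preserves quasi-isomorphisms of bounded complexes.

Over a regular local ring an acyclic periodic complex is contractible, because
its module of cycles is an infinite syzygy and hence free. So quasi-isomorphisms
of periodic complexes are homotopy equivalences. The letters $q$ and $Q$ always
denote powers of $p$, and $G^{[Q]}$ is the pull-back of $G$ by the $Q$-th power
map.

\begin{lem}\label{smith}
Let $S$ be regular local of dimension $n$ and characteristic $p$. Let $G$ be a
periodic complex with homology of finite length and let $y_1,\dots,y_i\in S$.
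Then:
\[
q^n\,h\big(G\otimes K(y_1,\dots,y_i)\big)\le
h\big(G^{\otimes q}\otimes K(y_1^q,\dots,y_i^q)\big).
\]
\end{lem}

\begin{proof}
By iteration it is enough to treat $q=p$. Let $S'$ be the localization of $S[t]$
at $\fm S[t]$, a regular local ring of dimension $n$.

Let $M$ be a periodic complex with an automorphism $\sigma$ satisfying
$\sigma^p=1$, and put $\Sigma=1+\sigma+\dots+\sigma^{p-1}$. With $\epsilon$ an
odd symbol, define a periodic complex $\sC(M)=M[t]\oplus\epsilon M[t]$ over
$S[t]$ by:
\[
x+\epsilon y\longmapsto(\delta x+t\Sigma y)+\epsilon\big((\sigma-1)x-\delta y\big).
\]
We first check that, if $h(M)$ is finite, then for $a=0,1$:
\begin{equation}\label{semicont}
\ell_{S'}\big(\HH_a(\sC(M)\otimes S')\big)\le h(M).
\end{equation}
Let $H$ be the localization of $\HH_a(\sC(M))$ at $(\fm,t)$. Then $H/tH$ embeds
in $\HH_a(\sC(M)/t)$. Since $\sC(M)/t$ is an extension of $M$ by $M[1]$, we get
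$\ell(H/tH)\le h(M)$. Thus $\dim H\le1$, and the multiplicity of $t$ on $H$ is at
most $h(M)$. By the associativity formula this multiplicity is at least
$\ell_{S'}(H\otimes S')$, which proves \eqref{semicont}.

For any periodic complex $X$, let $\sigma$ permute the factors of $X^{\otimes p}$
cyclically, with the usual signs, and put:
\[
\sT(X)=\sC(X^{\otimes p})\otimes S'.
\]
This is a functor on chain maps, and it takes multiplication by $y\in S$ to
multiplication by $y^p$. It has the following two properties.
\begin{itemize}
\item[(a)] If $X$ is contractible, then $\sT(X)$ is acyclic.
\item[(b)] If $0\to X'\to X\to X''\to0$ is an exact sequence of periodic
complexes, then $\sT(X)/\sT(X')\to\sT(X'')$ is a quasi-isomorphism.
\end{itemize}
Property (a) follows from \eqref{semicont}. For (b), filter $X^{\otimes p}$ by
the number of factors lying in $X'$. The extreme quotients are $X'^{\otimes p}$
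and $X''^{\otimes p}$. The others have the form
$M'\otimes_{\FF_p}\FF_p[\ZZ/p]$, because $\ZZ/p$ acts freely on its non-empty
proper subsets. The complex $\sC(\FF_p[\ZZ/p])$ becomes exact, hence
contractible, over $\FF_p(t)$. So these quotients contribute acyclic complexes,
and (b) follows.

Put $B(X)=\HH_0(\sT(X))$. By (b), the functor $B$ preserves finite direct sums
and is therefore additive. By (a) it factors through the homotopy category, and
by (b) again it takes distinguished triangles to exact sequences. On
$(S[a])^{\otimes p}$ we have $\sigma=1$ and $\Sigma=0$. Hence $B(S[a])\simeq S'$,
and the endomorphism ring $S$ of $S[a]$ acts on it through $y\mapsto y^p$.
Viewing $\HH_a(X)$ as the group of homotopy classes of maps $S[a]\to X$, we
obtain a natural transformation:
\begin{equation}\label{nat}
\bigoplus_{a=0,1}\HH_a(X)\otimes_SB(S[a])\longrightarrow B(X).
\end{equation}
Frobenius is flat on $S$, so the source also takes distinguished triangles to
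exact sequences. The map \eqref{nat} is bijective for $X=S$ and $X=S[1]$.

Up to homotopy, every periodic complex $X$ is built from these two by finitely
many cones. Indeed, map a periodic complex with zero differential to $X$,
surjectively on homology. The homology of the cone is a syzygy of $\HH(X)$.
After $n$ such steps the homology is free, and then the complex is homotopy
equivalent to its homology. So, by the five lemma, \eqref{nat} is always
bijective. In particular, if $h(X)$ is finite:
\begin{equation}\label{length}
\ell_{S'}(B(X))=p^n\,h(X).
\end{equation}

Finally, factor $y\colon X\to X$ as an inclusion $\iota$ into the mapping
cylinder $Y$, followed by a surjection $Y\to X$ with contractible kernel. By (a)
and (b) we have quasi-isomorphisms:
\[
\cone(\sT(y))\longleftarrow\cone(\sT(\iota))\longrightarrow
\sT(Y)/\sT(X)\longrightarrow\sT(\cone(y)).
\]
So $\sT(X\otimes K(y))$ is homotopy equivalent to $\sT(X)\otimes K(y^p)$. By
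induction on $i$:
\[
\sT\big(G\otimes K(y_1,\dots,y_i)\big)\simeq
\sC\big(G^{\otimes p}\otimes K(y_1^p,\dots,y_i^p)\big)\otimes S',
\]
where $\sigma$ acts trivially on the last Koszul complex. Now apply
\eqref{length} to the left side and \eqref{semicont} to the right side.
\end{proof}

We now set up the proof of Theorem \ref{main}. We may assume $\beta_p(c)>1$. Then
$c\ge3$ and $(c^2/p)^{1/3}>12\log40$, and differentiating shows that $\beta_p$ is
increasing on $[c,\infty)$.

Let $F$ be a reduced factorization of size $s\ge1$, viewed as a $\ZZ/2$-graded
free module with an odd operator of square $f$. Let $G=\mathrm{End}_S(F)$, with
differential $\delta$ the graded commutator with this operator. This is a
periodic complex of rank:
\[
\rho=4s^2.
\]
It is also a differential algebra. So, after any base change, a scalar which
kills the homology class of $1$ is null-homotopic on $G$, and hence on the tensor
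product of $G$ with any complex.

The entries of $\delta$ lie in $\fm$, so $1$ is not a boundary. The homology of
$G$ is supported in the singular locus of $R$, since $F$ is contractible at all
other primes. Localize at a minimal prime of this support and discard the
contractible summands of $F$. This does not increase $s$, and the new ring has
dimension at least $c+1$. Then complete and extend the residue field. As
$\beta_p$ is increasing, we are reduced to proving $s\ge\beta_p(n-1)$ under the
following assumptions, which we keep until the end of the proof:
\[
S=\bk[[x_1,\dots,x_n]],\qquad\bk=\bar\bk,\qquad n\ge4,\qquad0<h(G)<\infty.
\]
We are free to replace $F$ by $F^{[Q]}$, which is a reduced factorization of
$f^Q$ of the same size.

\medskip

Given a system of parameters $g_0,\dots,g_{n-1}$ of $S$, we write $J$ for the
ideal it generates and $e=\ell(S/J)$. The ring $S$ is free of rank $e$ over
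$A=\bk[[g_0,\dots,g_{n-1}]]$. Let $V$ be the ring of the order valuation of $A$.
It has uniformizer $g_0$ and residue field $\bk(\PP^{n-1})$. We call the
one-dimensional domain $C=S\otimes_AV$ the \emph{generic curve} of $J$.

\begin{lem}\label{param}
After replacing $G$ by a Frobenius pull-back, there are a system of parameters
$g_0,\dots,g_{n-1}$ and an integer $\gamma\ge0$ such that, for all $Q$:
\begin{itemize}
\item[(i)] for each $i$, the element $g_i^{Q+\gamma}$ is null-homotopic on
$G^{[Q]}\otimes S[J/g_i]$;
\item[(ii)] the $C$-submodule of $\HH(G^{[Q]}\otimes C)$ generated by $1$ has
length at least $eQ/2-\gamma$ over $V$.
\end{itemize}
\end{lem}

\begin{proof}
For $\fm$-primary ideals $\fa$ and $\fc$, write $\mult(\fa)$ for the multiplicity
of $\fa$, and $\mult(\fa|\fc)$ for the mixed multiplicity of $n-1$ copies of
$\fa$ and one copy of $\fc$. Mixed multiplicities are multilinear with respect to
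products of ideals and monotone with respect to inclusions, see
\cite[Chapter 17]{HS06}. By \cite{Ree61,RS78}, there are positive integers
$d_\nu$, indexed by the Rees valuations $\nu$ of $\fa$, such that for all $\fc$
and all $0\ne x\in\fm$:
\begin{equation}\label{rees}
\mult(\fa|\fc)=\sum d_\nu\,\nu(\fc),\qquad
\mult(\fa;S/(x))=\sum d_\nu\,\nu(x).
\end{equation}
For $\fa=J$, these valuations are the ones lying over $V$, and the $d_\nu$ are
their residue degrees.

The matrix $\delta$ has rank $r=\rho/2$ at every point of the punctured spectrum.
So its ideals of minors $I_1,\dots,I_r$ are $\fm$-primary. Put $\fu=I_r$ and
$\fv=I_{r-1}$. Let $O\supset S$ be a local domain in which all the $I_i$ become
principal. Row and column operations over $O$ bring $\delta$ to diagonal form,
with non-zero entries $a_1\mid\dots\mid a_r$. The kernel of $\delta$ is the
saturation of its image, and the same holds for $\delta^{[Q]}$. Therefore:
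\begin{equation}\label{ann}
\mathrm{Ann}_O\,\HH(G^{[Q]}\otimes O)=(a_r^Q),\qquad\text{where } a_r\fv O=\fu O.
\end{equation}
This ideal is also the annihilator of the class of $1$.

With a bar denoting integral closure, consider the graded family of ideals
$\fb_t=(\overline{\fu^t}:\fv^t)$. Choose $b$ with $\fm^b\subset\fu$. Since
$\fu\subset\fm\fv$, we have $\fm^{bt}\subset\fb_t\subset\fm^t$. The equality of
volume and multiplicity for graded families (cf.\ \cite{Mus02}) says that the
following two limits exist and agree:
\[
v=\lim_{t\to\infty}\frac{\mult(\fb_t)}{t^n}
=\lim_{t\to\infty}\frac{n!\,\ell(S/\fb_t)}{t^n}\ge1.
\]

\begin{claim}\label{ortho}
Put $D_t=\big(\mult(\fb_t|\fu)-\mult(\fb_t|\fv)\big)/t^{n-1}$. Then
$\liminf D_t\ge v$.
\end{claim}

\begin{proof}[Proof of the claim]
Fix $t$ and an integer $N>b$, and put $\fa=\fb_t^{N-1}\fu^t$, so that
$\fa\subset\fm^{Nt}$. As $\bk$ is infinite, we can choose $x\in\fv$ with
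$\nu(x)=\nu(\fv)$ for all Rees valuations $\nu$ of $\fu$ and of $\fa$. Let $l$ be
a large integer.

If $yx^{lt}\in\fa^l$, then $\nu(y)\ge lNt\,(\nu(\fu)-\nu(\fv))$ for every Rees
valuation $\nu$ of $\fu$. Hence $(\fa^l:x^{lt})\subset\fb_{lNt}$.

For a Rees valuation $\nu$ of $\fa$ we have
$\nu(x)\le b\,\nu(\fm)\le b\,\nu(\fa)/(Nt)$. So, for $i<lt$ and
$l'=\lfloor l(1-b/N)\rfloor$, the Brian\c{c}on-Skoda theorem gives
$(\fa^l:x^i)\subset\overline{\fa^{l'}}\subset\fa^{l'-n}$. The colengths of
$(\fa^l:x^i)$ and $(\fa^l:x^{i+1})$ differ by the colength of $(\fa^l:x^i)+(x)$.
Summing over $0\le i<lt$, we get:
\[
\ell(S/\fb_{lNt})\le\ell(S/\fa^l)-lt\,\ell\big(S/(\fa^{l'-n}+(x))\big).
\]
Multiply by $n!/l^n$, let $l\to\infty$ and use \eqref{rees}. This gives:
\[
v\,(Nt)^n\le\mult(\fa)-nt\,(1-b/N)^{n-1}\mult(\fa|\fv).
\]
Now expand by multilinearity and divide by $(N-1)^nt^n$. We obtain:
\[
v\Big(1+\frac n{N-1}\Big)\le\frac{\mult(\fb_t)}{t^n}+\frac n{N-1}\,D_t+O(N^{-2}),
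\]
where the error term is uniform in $t$ because $\fm^{bt}\subset\fb_t$. The claim
follows by letting first $t$ and then $N$ go to infinity.
\end{proof}

We return to the lemma. Let $t$ be a power of $p$ and put
$I=\fb_tI_1\cdots I_r$. The last $r$ factors do not depend on $t$. So, by the
claim and multilinearity, we can fix $t$ so large that:
\begin{equation}\label{half}
t\,\big(\mult(I|\fu)-\mult(I|\fv)\big)\ge\mult(I)/2.
\end{equation}
Let $J=(g_0,\dots,g_{n-1})$ be a minimal reduction of $I$. Then $e=\mult(I)$ and
$\mult(J|\fc)=\mult(I|\fc)$ for all $\fc$. We check (i) and (ii) for $G^{[t]}$.

Put $O_i=S[J/g_i]$ and let $O_i'$ be its normalization. It is finite over $O_i$,
and the two rings agree after inverting $g_i$. So $g_i^\gamma O_i'\subset O_i$
for $\gamma$ large. The ideal $IO_i'=g_iO_i'$ is invertible, hence so are its
factors $I_1O_i',\dots,I_rO_i'$. As $I\subset\fb_t$, we get
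$g_i\fv^tO_i'\subset\fu^tO_i'$. By \eqref{ann} we can therefore write
$g_i\cdot1=\delta^{[t]}y$ with $y\in G^{[t]}\otimes O_i'$. Raise all coordinates
to the $Q$-th power and multiply by $g_i^\gamma$. This shows that
$g_i^{Q+\gamma}\cdot1$ is a boundary in $G^{[tQ]}\otimes O_i$, which is (i).

Let $C'$ be the normalization of $C$, which is finite over $C$. Its localizations
at maximal ideals are the rings of the Rees valuations $\nu$ of $J$. By
\eqref{ann}, an element of $C$ which kills $1\in\HH(G^{[tQ]}\otimes C)$ lies in
the ideal:
\[
\{y\in C'\mid\nu(y)\ge tQ\,(\nu(\fu)-\nu(\fv))\text{ for all such }\nu\}.
\]
By \eqref{rees} and \eqref{half}, this ideal has colength at least $eQ/2$ over
$V$. This gives (ii) as soon as $\gamma\ge\ell_V(C'/C)$.
\end{proof}

From now on $G$, the $g_i$ and $\gamma$ are as in Lemma \ref{param}. Put
$P=\bk[g_0,\dots,g_{n-1}]$ and $\PP^{n-1}=\Proj(P)$, and note that $S$ is flat
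over $P$. In the next lemma, the factor $q^{-(n-i)}$ is what we gain from Lemma
\ref{smith}, and the factor $\rho^q$ is what we pay for it.

\begin{lem}\label{sections}
Let $L_1,\dots,L_i\in P$ be independent linear forms, with $0\le i<n$. Then, for
all $q$ and $Q$:
\[
h\big(G^{[Q]}\otimes S/(L_1,\dots,L_i)\big)\le
\frac{\rho^q\,e}{q^{n-i}}\binom{n(Q+\gamma)+n-i-1}{n-i}.
\]
\end{lem}

\begin{proof}
Put $\bar S=S/(L_1,\dots,L_i)$, $X=(G^{[Q]})^{\otimes q}$ and $w=Q+\gamma$. The
$L_1,\dots,L_i$ form a regular sequence, so $S/(L_1^q,\dots,L_i^q)$ has a
filtration with $q^i$ quotients isomorphic to $\bar S$. By Lemma \ref{smith}:
\[
q^n\,h(G^{[Q]}\otimes\bar S)\le q^i\,h(X\otimes\bar S).
\]
The length of $\bar S/J^{nw}\bar S$ is $e$ times the binomial coefficient of the
statement, and $X$ has rank $\rho^q$. So it suffices to prove that
$\HH(X\otimes\bar S)$ embeds in $\HH(X\otimes\bar S/J^{nw}\bar S)$. In other
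words, we have to show that the following map is zero:
\begin{equation}\label{zero}
\HH(X\otimes J^{nw}\bar S)\longrightarrow\HH(X\otimes\bar S).
\end{equation}

Blow up the origin in the affine space with coordinate ring $P/(L_1,\dots,L_i)$,
and let $E$ be the exceptional divisor. For $a\ge0$, take the \v Cech complex of
$\cO(-aE)$ for the $n$ charts given by $g_0,\dots,g_{n-1}$, and tensor it over
$P$ with $S$. Call the result $Z_a$. By flatness, $Z_a$ is quasi-isomorphic to
$J^a\bar S$, compatibly with the inclusions.

Filter $X\otimes Z_a$ by \v Cech degree, which runs from $0$ to $n-1$. On an
intersection of charts contained in the $k$-th one, the inclusion
$Z_{a+w}\to Z_a$ is identified with multiplication by $g_k^w$. By Lemma
\ref{param} (i), the map $X\otimes Z_{a+w}\to X\otimes Z_a$ is therefore zero on
the homology of each quotient of the filtration. So it raises by one the induced
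filtration on homology. The map \eqref{zero} is a composite of $n$ such maps,
hence it vanishes.
\end{proof}

We now pair $G$ with coherent sheaves $\cF$ on $\PP^{n-1}$. Write $\check C(\cF)$
for the \v Cech complex of the standard affine cover, and put:
\[
N(\cF)=\bigoplus_{t\ge0}\check C(\cF(t)),\qquad
h_Q(\cF)=\dim_\bk\HH\big(G^{[Q]}\otimes_PN(\cF)\big).
\]
Here $N(\cF)$ is a bounded complex of $P$-modules, and the functor $N$ is exact.
So, in a short exact sequence of sheaves, the value of $h_Q$ on any term is at
most the sum of its values on the other two. Also, $N(\cF(1))$ is a subcomplex of
$N(\cF)$ with quotient $\check C(\cF)$, on which the $g_i$ act as zero. Since
$G^{[Q]}/JG^{[Q]}$ has dimension $\rho e$, we get:
\begin{equation}\label{step}
h_Q(\cF(1))\le h_Q(\cF)+\rho e\sum_k\hh^k(\cF).
\end{equation}

Put $j=\lfloor n/2\rfloor$ and $m=n-1-j\ge1$. Multiplication of binary forms
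gives a finite surjective morphism:
\[
\pi\colon W=(\PP^1)^j\times\PP^m\longrightarrow\PP^{n-1},\qquad
\pi^*\cO(1)=\cO(1,\dots,1;1).
\]
Our sheaves will be direct images of line bundles on $W$.

\begin{lem}\label{lower}
Let $\cL$ be a line bundle on $W$ and $\cF=\pi_*\cL$. For all $t\ge0$ we have:
\[
h_Q(\cF)\ge\big(eQ/2-et-\gamma\big)\,\hh^0(\cF(t)).
\]
\end{lem}

\begin{proof}
Let $\Bbbk$ be the function field of $W$. The assignment
$g_i\mapsto(g_i/g_0)\tau$ defines a flat local map $V\to\Bbbk[[\tau]]$ taking the
uniformizer $g_0$ to $\tau$. Let $U$ be the submodule of
$\HH(G^{[Q]}\otimes_A\Bbbk[[\tau]])$ generated by $1$ over
$S\otimes_A\Bbbk[[\tau]]$. It is finite-dimensional over $\Bbbk$. By flatness and
Lemma \ref{param} (ii), its dimension is at least $eQ/2-\gamma$. As $U$ is
generated by $e$ elements over $\Bbbk[[\tau]]$, we get:
\[
u=\dim_\Bbbk(\tau^tU)\ge eQ/2-et-\gamma.
\]
Since $\tau$ is the image of $g_0$, the space $U$ is spanned over $\Bbbk$ by
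$S\cdot1$. So we can choose $y_1,\dots,y_u\in S$ such that the classes
$\tau^ty_k\cdot1$ form a $\Bbbk$-basis of $\tau^tU$.

Trivialize $\cL$ at the generic point of $W$. A section $\xi$ of $\cF(t')$ over
the chart $g_0\ne0$ then gives an element $\xi/g_0^{t'}$ of $\Bbbk$. Project
$N(\cF)$ onto this chart in \v Cech degree zero and send $\xi$ to
$(\xi/g_0^{t'})\tau^{t'}$. This is a map of complexes of $P$-modules
$N(\cF)\to\Bbbk[[\tau]]$.

Let $\xi$ run through a basis of $\HH^0(\cF(t))$. The elements
$(y_k\cdot1)\otimes\xi$ are cycles of $G^{[Q]}\otimes_PN(\cF)$. Their images
$(\xi/g_0^t)\,\tau^ty_k\cdot1$ in $U$ are linearly independent over $\bk$, hence
so are their homology classes.
\end{proof}

In the next lemma, and in the proof of the theorem, $o(1)$ denotes a quantity
which tends to zero as $Q\to\infty$, all other data being fixed.

\begin{lem}\label{upper}
Fix $q$ and a real number $z>0$, and put $\lambda=n/q$. For all integers
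$b_1,\dots,b_j$ in $[0,zQ]$ we have:
\[
h_Q\big(\pi_*\cO(-b_1,\dots,-b_j;0)\big)\le
\Big(\frac{\rho^q\,e}{m!}\,(z+\lambda)^j\lambda^{n-j}+o(1)\Big)Q^n.
\]
\end{lem}

\begin{proof}
Let $Z\subset W$ be obtained by fixing a point in each of $i$ of the factors
$\PP^1$. Then $\pi$ maps $Z$ onto the space of multiples of a fixed binary form
of degree $i$. This is a linear subspace defined by $i$ independent forms
$L_1,\dots,L_i$, and the degree of $Z$ over it is $(n-1-i)!/m!$.

By the K\"unneth formula, $\cO_Z(t)$ has only $\HH^0$ for $t\ge0$, and at most
top cohomology for $t<0$. Hence $N(\pi_*\cO_Z)$ is quasi-isomorphic to a free
module of rank $(n-1-i)!/m!$ over $P/(L_1,\dots,L_i)$. Lemma \ref{sections} gives,
uniformly in $Z$:
\[
h_Q(\pi_*\cO_Z)\le
\Big(\frac{(n-1-i)!}{m!}\cdot\frac{\rho^q\,e\,\lambda^{n-i}}{(n-i)!}+o(1)\Big)Q^{n-i}
\le\Big(\frac{\rho^q\,e\,\lambda^{n-i}}{m!}+o(1)\Big)Q^{n-i}.
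\]

On the $k$-th factor $\PP^1$, the sheaf $\cO(-b_k)$ is the kernel of the
restriction of $\cO$ to $b_k$ distinct points. Use these exact sequences one
factor at a time. The left side of the lemma is then bounded by a sum of terms
$h_Q(\pi_*\cO_Z)$, of which at most $\binom ji(zQ)^i$ have $Z$ of codimension
$i$. The binomial formula concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\Lambda=\log(400\,n\rho)=\log(1600\,ns^2)$. The inequality
$s\ge\beta_p(n-1)$ is equivalent to:
\begin{equation}\label{goal}
\Lambda^3\ge\frac{(n-1)^2}{216\,p}.
\end{equation}
This is clear if $\log\rho>n$. Otherwise, let $q\ge1$ be the largest power of $p$
such that $q\log\rho\le n$. Put $\lambda=n/q$ and $z=40\lambda$. Since
$\log\rho>1$, we have:
\begin{equation}\label{choice}
\rho^q\le\exp(n),\qquad40\le z\le40\,n,\qquad z<40\,p\log\rho\le40\,p\Lambda.
\end{equation}

Let $T_j$ be the Chebyshev polynomial of degree $j$ and put $\mu=2(z/4)^j$. Then:
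\[
\mu\,T_j(1+2x/z)=\prod_{k=1}^j(x+\alpha_k),\qquad\text{with }0<\alpha_k<z,
\]
and this polynomial has absolute value at most $\mu$ on $[-z,0]$. We set:
\[
a_k=\lfloor\alpha_kQ\rfloor,\qquad b=\lfloor zQ\rfloor,\qquad
\cF=\pi_*\cO(a_1,\dots,a_j;b),
\]
and we measure all dimensions against the quantity:
\[
\Theta=\frac{e\,\mu\,z^m}{m!}\,Q^n.
\]
For $t\ge-b$, the K\"unneth formula gives:
\begin{equation}\label{table}
\sum_k\hh^k(\cF(t))=\binom{b+t+m}{m}\prod_{k=1}^j|a_k+t+1|,
\end{equation}
and for $t\ge0$ only $\hh^0$ contributes.

First we bound $h_Q(\cF)$ from below. Lemma \ref{lower} with
$t=\lfloor Q/4\rfloor$, together with \eqref{table}, gives:
\[
h_Q(\cF)\ge\Big(\frac14\,T_j\Big(1+\frac1{2z}\Big)-o(1)\Big)\Theta.
\]

Next we bound it from above. For $-b\le t<0$, the number \eqref{table} is at most
$(\mu z^m/m!+o(1))Q^{n-1}$. Applying \eqref{step} $b$ times, we find:
\[
h_Q(\cF)\le h_Q(\cF(-b))+(\rho z+o(1))\,\Theta.
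\]
Lemma \ref{upper} applies to $\cF(-b)$. Using $j\le n/2$, \eqref{choice} and
$4.1/40<\exp(-2)$, we have:
\[
\frac{\rho^q(z+\lambda)^j\lambda^{n-j}}{\mu\,z^{m+1}}
=\frac{\rho^q}{2}\cdot\frac{4.1^{\,j}}{40^{\,n-j}}
\le\rho^q\Big(\frac{4.1}{40}\Big)^{n/2}\le1.
\]
So $h_Q(\cF(-b))\le(z+o(1))\,\Theta$.

Comparing the two bounds and letting $Q\to\infty$, we obtain:
\[
T_j\Big(1+\frac1{2z}\Big)\le4z(\rho+1).
\]
For $y\ge0$ one has $T_j(1+y)\ge\frac12(1+\sqrt{2y})^j$. As $\rho\ge4$ and
$z\le40n$, this gives:
\[
(1+z^{-1/2})^j\le8z(\rho+1)\le400\,n\rho.
\]
Since $z\ge40$, we have $\log(1+z^{-1/2})\ge0.9\,z^{-1/2}$. Together with
$j\ge(n-1)/2$ and \eqref{choice}, this yields:
\[
\Lambda\ge\frac{0.45\,(n-1)}{\sqrt{40\,p\Lambda}}.
\]
Squaring gives \eqref{goal}, because $40/0.45^2<216$.
\end{proof}

For vector bundles, the theorem reads as follows.

\begin{corol}
Let $X\subset\PP^{N}$ be a smooth hypersurface of degree $d$ over an
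algebraically closed field of characteristic $p$, with $N\ge2$. Let $\cE$ be an
ACM bundle on $X$ which is not a direct sum of twists of $\cO_X$. Then the module
$\bigoplus_t\HH^0(\cE(t))$ needs at least $\beta_p(N)$ generators, and $\cE$ has
rank at least $\beta_p(N)/d$.
\end{corol}

\begin{proof}
The cone over $X$ is an isolated hypersurface singularity of dimension $N$ and
multiplicity $d$. At its vertex, the module of sections is MCM and not free, so
Theorem \ref{main} applies with $c=N$. The number of generators of an MCM module
is at most its multiplicity, which here is $d$ times the rank of $\cE$.
\end{proof}

\begin{rmk}
Suppose that a periodic complex $G$ has a finite filtration whose quotients are
free with zero differential. Then
$h(G^{\otimes p})\le\mathrm{rk}(G)^{p-1}h(G)$. If $0<h(G)<\infty$, Lemma
\ref{smith} alone then gives $\mathrm{rk}(G)^{p-1}\ge p^n$. For $p=2$ this is the
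argument of \cite{Van26}.

Without such a filtration the conclusion is false. Take $n=3$, let $\varphi$ be
the skew-symmetric matrix of the cross product with $x=(x_1,x_2,x_3)^t$, and let
$\psi=xx^t$. The resulting periodic complex has homology $\bk$ and rank $6<2^3$.
This is why we had to bound $h(G^{\otimes q})$ through null-homotopies, in Lemma
\ref{sections}.
\end{rmk}

\begin{rmk}
The exponent $2/3$ arises from two estimates. Lemma \ref{smith} lets us shorten
the interval of twists that we must cross from length about $n$ to length about
$p\log\rho$. A Chebyshev polynomial of degree $n/2$ on this interval then forces
$\log\rho$ to be at least a constant times $n/\sqrt{p\log\rho}$. An exponential
bound would follow if the interval could be taken of bounded length, but we have
not been able to achieve this.
\end{rmk}

\end{document}
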